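# Optimal Inference on Semi/nonparametric Conditional Moment Models without Linearization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately a functional of a nonlinear, possibly ill-posed conditional moment model can be estimated, and we attain that accuracy without knowing the operator. Residuals are bounded and may be nonsmooth. We show that: (1) near a point identified distribution, under entropy and rate conditions that involve no derivative, every decision problem with bounded loss has asymptotically the minimax risk of a Gaussian inverse problem with a *known nonlinear* operator; (2) one confidence set has asymptotic coverage uniformly over all distributions in the model, identified or not, and attains the Gaussian minimax radius, including its constant, near every distribution covered by (1); (3) in triangular nonparametric quantile IV designs with smoothness $s$, dimension $d$ and ill-posedness $a$, a linear functional with a finite efficiency bound is root-$n$ estimable if and only if $s\ge a+d/4$; (4) for almost every analytic quantile IV design with more instruments than regressors, the optimal $L^2$ rate is $n^{-1/4+o(1)}$, although the linearized problem permits only logarithmic rates.

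## 1. Introduction

Let $Z_1,\dots,Z_n$ be independent copies of $Z=(Y,X)$, and suppose that an unknown $\alpha_0\in\mathcal A$ satisfies
$$E[\rho(Z,\alpha_0)\mid X]=0\quad\text{a.s.}\tag{1.1}$$
The parameter may contain Euclidean components and unknown functions of endogenous variables. The known residual $\rho$ may be nonlinear and discontinuous in it. The leading nonlinear example is nonparametric quantile instrumental variables regression (NPQIV), where $\rho=1\{Y_1\le h(Y_2)\}-\gamma$ (Chernozhukov and Hansen, 2005; Horowitz and Lee, 2007). We study inference on a functional $\phi(\alpha_0)$.

Chen and Pouzo (2015) sought inference that works whether or not $\phi(\alpha_0)$ is root-$n$ estimable, and obtained it from sieve Wald and quasi likelihood ratio statistics. Their theory measures information by the derivative $T$ of $\alpha\mapsto m(\cdot,\alpha)=E[\rho(Z,\alpha)\mid X=\cdot]$. It requires point identification, a criterion comparable to $\|T(\alpha-\alpha_0)\|^2$, and negligible bias and nonlinearity (their Assumptions 3.1, 3.4(ii) and 3.5). Their sufficient conditions for NPQIV include a rate faster than $n^{-1/4}$. Two questions remain. What is the best possible accuracy when linearization is not assumed to work? Can one procedure attain it and stay valid when identification fails?

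We answer both questions. Locally, model (1.1) is exactly as hard as observing the standardized nonlinear map $m(\cdot,\alpha)$ in white noise of level $n^{-1/2}$. This holds for regular, irregular and nondifferentiable functionals alike. The map can be learned well enough from a vanishing fraction of the sample, so not knowing it costs nothing asymptotically. An observable diagnostic indicates when the Gaussian approximation can be used, which yields coverage with no identification condition.

Solving the Gaussian problem for NPQIV shows that $T$ can mislead in both directions. In triangular designs, a functional with a finite efficiency bound may be estimable only at a logarithmic rate. In almost every analytic design with at least as many instruments as regressors, $T$ is severely ill-posed and yet the whole function is estimable at a polynomial rate. These two cases occur for designs with the same $T$.

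Efficiency bounds for regular functionals are due to Chamberlain (1987) and Ai and Chen (2012), and for average derivatives in NPQIV to Chen, Pouzo and Powell (2019). For linear residuals, Chen and Reiss (2011) and Chen and Christensen (2018) obtain minimax rates, and Bennett et al. (2023) obtain root-$n$ inference under source conditions. The NPQIV rates of Horowitz and Lee (2007), Chen and Pouzo (2012) and Dunker et al. (2014) rest on conditions under which the derivative controls the nonlinear map. Chernozhukov, Newey and Santos (2023) give valid tests under partial identification, but not optimal lengths. Smucler, Robins and Rotnitzky (2025) and Graham and Rotnitzky (2026) show that Wald intervals lack uniformity even for linear residuals.

The closest limit experiment is that of Andrews and Mikusheva (2022), which concerns finitely many weak moments and $n^{-1/2}$-neighborhoods. White noise approximations go back to Brown and Low (1996) and Nussbaum (1996); Meister (2011) treats functional linear regression. We borrow localization by sample splitting from this literature, and the use of an identification check from two-step methods such as I. Andrews (2018). We know of no earlier attainable optimality theory for arbitrary functionals of (1.1).

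Section 2 describes the procedure and previews the results. Section 3 states the conditions, Section 4 gives the general theorems, and Section 5 applies them to NPQIV. Section 6 concludes. All proofs are in the Appendix.

**Notation.** We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm and TV for total variation distance. Constants $c,C>0$ do not depend on $n$ and may change between occurrences. "Wpa1" means with probability approaching one. Decision rules may be randomized. Function classes are pointwise measurable. If a selection made from the training data is not measurable, probabilities over those data are outer probabilities.

## 2. Inference from a Fitted Gaussian Model: An Overview

### 2.1 The procedure

Throughout, $\rho\in\mathbb R^{d_\rho}$ and $|\rho|\le1$. Let $\mathcal M$ be the set of **all** pairs $(P,\alpha)$ with $\alpha\in\mathcal A$ and $E_P[\rho(Z,\alpha)\mid X]=0$.

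The researcher chooses a pseudometric $\mathsf d$ on $\mathcal A$ and instruments $p^J(x)\in\mathbb R^J$, $J=1,2,4,\dots$, with nested spans and $\sup_x|p^J(x)|^2\le\xi^2J$. Put
$$g_J(Z,\alpha)=\rho(Z,\alpha)\otimes p^J(X),\qquad M_n=\log\log n,\qquad \epsilon_n=1/(5+\log M_n).$$
Let $\mathcal J_n$ contain the powers of two up to $n^{1/3}/\log n$. Split the sample into parts $I_1,I_2,I_3$ of sizes $n_1=n_2=\lceil\epsilon_nn\rceil$ and $n_3=n-2n_1$. Write $\bar g_{k,J}(\alpha)$ for the mean of $g_J$ over $I_k$.

**Localization.** Let
$$\widehat{\mathcal A}=\{\alpha\in\mathcal A:\ n_1|\bar g_{1,J}(\alpha)|^2\le9\xi^2JM_n\text{ for all }J\in\mathcal J_n\}.$$
If this set is empty, the output is arbitrary. Otherwise pick $\tilde\alpha\in\widehat{\mathcal A}$ and put $\hat\delta=\sup_{\alpha\in\widehat{\mathcal A}}\mathsf d(\alpha,\tilde\alpha)$. Let $\hat J$ be the largest $J\in\mathcal J_n$ with $M_nJ\hat\delta^2\le1$, or $1$ if there is none. We omit the subscript $\hat J$.

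**Fitting.** Put
$$\hat\mu(\alpha)=\sqrt{n_3}\,\{\bar g_2(\tilde\alpha)-\bar g_2(\alpha)\},\qquad \widehat D=\sup_{\alpha\in\widehat{\mathcal A}}\frac1{n_2}\sum_{i\in I_2}|g(Z_i,\alpha)-g(Z_i,\tilde\alpha)|^2 .$$
Let $\widehat\Omega$ be $\epsilon_nI$ plus the sample covariance of $g(Z_i,\tilde\alpha)$ over $I_2$. The *fitted model* is
$$\{N(\hat\mu(\alpha),\widehat\Omega):\alpha\in\widehat{\mathcal A}\}.\tag{2.1}$$

**Decision.** With an independent standard normal vector $\varsigma$, form
$$S=\sqrt{n_3}\,\bar g_3(\tilde\alpha)+\sqrt{\epsilon_n}\,\varsigma .$$
Given a loss $L_n(a,\alpha)\in[0,1]$, take a rule whose maximal risk in (2.1) is within $1/n$ of the minimax risk. Apply it to $S$ and call the result $\hat a_n$.

**Confidence set.** Let $\phi$ take values in a separable normed space. The *minimax radius* of a model at level $1-\tau$ is the infimum of the numbers $c$ for which some estimator $\hat\phi$ has $\sup_\alpha\Pr_\alpha(\|\hat\phi-\phi(\alpha)\|>c)\le\tau$. In (2.1), choose such a number $\hat\chi$ within $e^{-n}$ of the infimum, together with its estimator. Report
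$$\widehat C=\begin{cases}\{t:\|t-\hat\phi(S)\|\le\hat\chi\}&\text{if }\widehat D\le M_n^{-1/2},\\ \phi(\widehat{\mathcal A})&\text{otherwise.}\end{cases}$$

### 2.2 Preview of the main results

Fix $(P_0,\alpha_0)\in\mathcal M$. Unless another law is indicated, expectations are under $P_0$. Define
$$m(X,\alpha)=E[\rho(Z,\alpha)\mid X],\qquad\Sigma(X)=\operatorname{Var}(\rho(Z,\alpha_0)\mid X),\qquad Q(\alpha)=E[m'\Sigma^{-1}m],$$
and $\mathcal A(r)=\{\alpha:Q(\alpha)\le r^2\}$. In the *Gaussian benchmark* one knows $m$ and $\Sigma$ and observes
$$\mathbb Y=\Sigma^{-1/2}m(\cdot,\alpha)+N^{-1/2}\dot W,\qquad\alpha\in\mathcal A(r),\tag{2.2}$$
where $\dot W$ is standard white noise on $L^2(P_{0,X})^{d_\rho}$. Denote the law of $\mathbb Y$ by $G_{N,\alpha}$, the minimax risk by $\mathcal R_N(r)$, and the minimax radius by $\chi_N(\tau,r)$.

We compare (2.2) with the neighborhood
$$\mathcal N(r)=\{(P,\alpha)\in\mathcal M:\ dP/dP_0=1+\ell,\ |\ell|\le1,\ E\ell^2\le r^2\},$$
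over which both the parameter and the operator vary. Theorem 4.1 shows that $\mathcal R_n(r_n)$ is the minimax risk on $\mathcal N(r_n)$, up to arbitrarily small proportional changes of $n$ and $r_n$, and that $\hat a_n$ attains it. Theorem 4.2 does the same for $\widehat C$ and proves coverage on all of $\mathcal M$. Neither procedure depends on $P_0$ or $r_n$.

## 3. Regularity Conditions

The following conditions concern $P_0$. They are used for optimality and not for coverage.

**Assumption 3.1 (Residuals and instruments).**

(i) $\Sigma(X)\succeq cI$ a.s., and the eigenvalues of $E[p^Jp^{J\prime}]$ lie in $[c,C]$ for all $J$.

(ii) For all $\bar\alpha\in\mathcal A$ and $\delta>0$,
$$E\Big[\sup_{\mathsf d(\alpha,\bar\alpha)\le\delta}|\rho(Z,\alpha)-\rho(Z,\bar\alpha)|^2\ \Big|\ X\Big]\le C\delta^2\quad\text{a.s.}$$

(iii) For some $\nu\in(0,1)$ and all $\delta>0$, at most $\exp(C\delta^{-2\nu})$ balls of $\mathsf d$-radius $\delta$ cover $\mathcal A$.

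Let $\omega(r)=\sup\{\mathsf d(\alpha,\alpha_0):\alpha\in\mathcal A(r)\}$.

**Assumption 3.2 (Rates).** There are powers of two $J_n$ and numbers $r_n$, with $J_nM_n^2\le nr_n^2\le n^{1/3}/\log n$, such that:

(i) $\sup_{\alpha\in\mathcal A}\inf_{\Pi}\|\Sigma^{-1}m(\cdot,\alpha)-\Pi p^{J_n}\|_{L^2(P_0)}=o(n^{-1/2})$, where $\Pi$ ranges over $d_\rho\times J_n$ matrices;

(ii) $M_n\,nr_n^2\,\omega(Cr_n)^2\to0$ for every fixed $C$.

Assumption 3.2(i) asks for smoothness in the instrument. Assumption 3.2(ii) is a quantitative form of point identification. Up to powers of $M_n$, it asks that $J_n$ times the squared diameter of the local parameter set vanish. Logarithmic convergence rates are allowed. Nothing is assumed about $\phi$, and $m$ need not be differentiable.

## 4. Asymptotic Properties of the Fitted Gaussian Procedure

### 4.1 Comparison of experiments

The first lemma shows that the fitted model describes $S$ correctly whenever the diagnostic is passed. It uses neither assumption.

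**Lemma 4.1.** Uniformly over $(P,\alpha)\in\mathcal M$, we have $P(\alpha\notin\widehat{\mathcal A})\to0$ and
$$E_P\Big[1\{\alpha\in\widehat{\mathcal A},\ \widehat D\le M_n^{-1/2}\}\ \mathrm{TV}\big(\mathrm{Law}(S\mid I_1,I_2),\,N(\hat\mu(\alpha),\widehat\Omega)\big)\Big]\to0 .$$

The next two lemmas show that the fitted model is as informative as the benchmark, and that on a suitable submodel the data are no more informative. In both, Assumptions 3.1 and 3.2 hold and $\eta\in(0,1)$ is fixed.

**Lemma 4.2.** Uniformly over $\mathcal N(r_n)$, wpa1 $\widehat{\mathcal A}\subset\mathcal A((1+\eta)r_n)$ and $\widehat D\le M_n^{-1/2}$. There is a Markov kernel $\widehat{\mathsf K}$, depending on $P_0$ and the data in $I_1,I_2$, such that, uniformly over $\mathcal N(r_n)$,
$$\sup_{\alpha\in\widehat{\mathcal A}}\mathrm{TV}\big(\widehat{\mathsf K}\,N(\hat\mu(\alpha),\widehat\Omega),\ G_{(1-\eta)n,\alpha}\big)=o_P(1).$$

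**Lemma 4.3.** For large $n$ and each $\alpha\in\mathcal A((1-\eta)r_n)$ there is a law $P_\alpha$ with $(P_\alpha,\alpha)\in\mathcal N(r_n)$ and $P_{\alpha_0}=P_0$. There are Markov kernels $\mathsf K_n$ such that
$$\sup_{\alpha\in\mathcal A((1-\eta)r_n)}\mathrm{TV}\big(\mathsf K_nG_{(1+\eta)n,\alpha},\ P_\alpha^{\,n}\big)\to0 .$$

### 4.2 Local minimax risk

**Theorem 4.1.** Let Assumptions 3.1 and 3.2 hold. Then, for every sequence of losses with values in $[0,1]$ and every $\eta\in(0,1)$,
$$\begin{aligned}\mathcal R_{(1+\eta)n}((1-\eta)r_n)-o(1)&\le\inf_{a_n}\sup_{\mathcal N(r_n)}E_PL_n(a_n,\alpha)\\&\le\sup_{\mathcal N(r_n)}E_PL_n(\hat a_n,\alpha)\le\mathcal R_{(1-\eta)n}((1+\eta)r_n)+o(1).\end{aligned}$$
The infimum is over all procedures, including those that know $P_0$.

### 4.3 Confidence sets

**Theorem 4.2.** Let $\tau\in(0,1)$.

(1) Without Assumptions 3.1 and 3.2,
$$\liminf_{n\to\infty}\ \inf_{(P,\alpha)\in\mathcal M}P(\phi(\alpha)\in\widehat C)\ge1-\tau .$$

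(2) Let both assumptions hold and $0<\eta<\tau$. Then wpa1, uniformly over $\mathcal N(r_n)$, $\widehat C$ is a ball with radius
$$\hat\chi\le\chi_{(1-\eta)n}\big(\tau-\eta,(1+\eta)r_n\big)+e^{-n}.$$

(3) Let both assumptions hold and $0<\eta<1-\tau$. Suppose that, uniformly over $\mathcal N(r_n)$, another confidence set has asymptotic coverage at least $1-\tau$ and lies wpa1 within distance $c_n$ of some estimator. Then, for large $n$,
$$c_n\ge\chi_{(1+\eta)n}\big(\tau+\eta,(1-\eta)r_n\big).$$

**Remark 4.1.** Let $\phi$ be scalar. Suppose that, uniformly on $\mathcal A(2r_n)$,
$$\phi(\alpha)-\phi(\alpha_0)=E[q_n(X)'m(X,\alpha)]+o(\sigma_n/\sqrt n),\qquad\sigma_n^2=E[q_n'\Sigma q_n]\ge c .$$
The benchmark estimator $\phi(\alpha_0)+\langle\Sigma^{1/2}q_n,\mathbb Y\rangle$ shows that $\hat\chi\le(1+o_P(1))\Phi^{-1}(1-\tau/2)\sigma_n/\sqrt n$. If $q_n=\Sigma^{-1}Tv_n^*$, where $v_n^*$ is the sieve Riesz representer of Chen and Pouzo (2015), this is the half-length of their optimally weighted Wald interval. Uniform validity then costs nothing to first order.

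## 5. Verification of the Assumptions and Optimal Rates for NPQIV

Let $Y_1=h_0(Y_2)+U$ with $\Pr(U\le0\mid X)=\gamma\in(0,1)$. To avoid boundary effects, let $Y_2\in\mathbb T^d$ and $X\in\mathbb T^{d_x}$, where $\mathbb T=\mathbb R/\mathbb Z$. The density of $X$ is bounded above and away from zero. Take
$$\mathcal A=\{h:\|h\|_{C^s}\le B\},\qquad s>d,\qquad\|h_0\|_{C^s}<B,\qquad\mathsf d(h,\bar h)=\|h-\bar h\|_\infty^{1/2},$$
where $C^s$ is the Hölder space. The instruments $p_1,p_2,\dots$ are the real orthonormal trigonometric basis, ordered by frequency. The norm $\|\cdot\|_2$ refers to Lebesgue measure.

In this section $\chi_N$ stands for $\chi_N(\tau,r)$, where $\tau\in(0,1/2)$ and the ratios $N/n$ and $r/r_n$ are any fixed positive numbers. By Theorem 4.2, each bound on $\chi_N$ is a bound on the optimal radius in the original model and on the radius of $\widehat C$.

### 5.1 Triangular designs

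**Condition 5.1.**

(i) $d_x=d$ and $Y_2=X+V+\lambda U \pmod 1$, where $\lambda\in\mathbb R^d$, $X$ is uniform, and $X,V,U$ are independent. The distribution function $F$ of $U$ has a smooth, bounded, positive density $f$.

(ii) For some $a>0$, the Fourier coefficients of the law of $V$ satisfy $|\varphi_k|\asymp(1+|k|)^{-a}$ (mild case) or $|\varphi_k|\asymp\exp(-c_1|k|^a)$ (severe case).

(iii) $s\ge2d$, and $|\lambda|\,\|\nabla(h-h_0)\|_\infty\le1/2$ on $\mathcal A$.

(iv) $\phi(h)=\int wh$, where $w$ is a trigonometric polynomial with $\lambda'\nabla w\not\equiv0$.

Here $T\Delta(x)=f(0)E\Delta(x+V)$. The efficiency bound is therefore finite in both cases:
$$\sigma^2=\gamma(1-\gamma)f(0)^{-2}\sum_k|w_k/\varphi_k|^2 .$$
Put $\varrho_n=n^{-4s/(4s+4a+d)}$ in the mild case and $\varrho_n=(\log n)^{-2s/a}$ in the severe case.

**Theorem 5.1.** Under Condition 5.1, Assumptions 3.1 and 3.2 hold for suitable $J_n,r_n$, and:

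(1) $\chi_N\asymp n^{-1/2}+\varrho_n$. Thus $\phi$ is locally uniformly root-$n$ estimable if and only if the case is mild and $s\ge a+d/4$.

(2) In the mild case with $s>a+d/4$, $\sqrt N\chi_N\to\Phi^{-1}(1-\tau/2)\,\sigma$.

(3) Any interval with asymptotic coverage $1-\tau$ uniformly on $\mathcal N(r_n)$ has length at least $c\varrho_n$ with probability bounded away from zero, under $P_0$ itself.

Below the threshold, no interval of Wald length can be locally uniformly valid. The rate $\varrho_n$ is known for *quadratic* functionals of linear models (Bickel and Ritov, 1988; Chen and Christensen, 2018; Breunig and Chen, 2021). Here it arises for a linear functional, through the curvature of the model.

### 5.2 Generic analytic designs

Fix $c_0>0$. Let $\mathcal B$ be the Hilbert space of analytic functions of $x$ with orthonormal basis $e_j=\exp(-c_0j^{1/d_x})p_j$. Let $f(u,y\mid x)$ be the conditional density of $(U,Y_2)$ given $X$.

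Call $f$ an *analytic design* if it obeys the quantile restriction and $(u,y)\mapsto f(u,y\mid\cdot)$ is a real-analytic $\mathcal B$-valued map near $[-2B,2B]\times\mathbb T^d$. Joint real-analyticity of $f$ suffices for the latter if $c_0$ is small.

For such a design, $T\Delta=\int f(0,y\mid\cdot)\Delta(y)\,dy$ is severely ill-posed. The perturbation $\Delta=cK^{-s}\cos(2\pi Ky_1)$, with $K$ a large multiple of $\log n$, has $\|T\Delta\|_2\le1/n$. So the *linearized* benchmark has minimax $L^2$ radius at least $c(\log n)^{-s}$.

To define "almost every", let $\upsilon_j$ be independent and uniform on $[-1,1]$, and put
$$b=\sum_jj^{-1}\upsilon_je_j,\qquad\Lambda(u)=u^2e^{-u^2},\qquad f_{t,b}(u,y\mid x)=f(u,y\mid x)+t\,b(x)\Lambda'(u).$$
This lets the skewness of $U$ vary with the instrument. It leaves unchanged the quantile restriction, the law of $(Y_2,X)$, the operator $T$, and hence every efficiency bound for a functional of $h$. If $f\ge c|\Lambda'|$, then $f_{t,b}$ is a density for small $t$.

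A property that holds for every $f$ and almost every $b$ is generic in the sense of prevalence (Hunt, Sauer and Yorke, 1992). D. Andrews (2017) and Chen et al. (2014) give genericity results for completeness.

**Theorem 5.2.** Let $f$ be any analytic design. For almost every $b$, and every $t\ne0$ with $f_{t,b}\ge0$, the following hold under $f_{t,b}$.

(1) $h_0$ is identified in $\mathcal A$, and Assumptions 3.1 and 3.2 hold with $r_n=n^{-1/2+o(1)}$. If $h\in\mathcal A$ and $\varepsilon=\|h-h_0\|_2$ is small and positive, then
$$Q(h)^{1/2}\ge c\,\varepsilon^2\exp\{-C(\log1/\varepsilon)^{d/d_x}\}.\tag{5.1}$$

(2) Let $d_x>d$. Then $\chi_N=n^{-1/4+o(1)}$ for $h$ in $L^2$, and $\chi_N=n^{-s/(4s+2d)+o(1)}$ for $h$ at a point or in sup norm. For linear functionals with $|\phi(\Delta)|\le C\|T\Delta\|_2$, we have $\chi_N\le n^{-1/2+o(1)}$.

(3) For $h$ in sup norm, $\chi_N\le n^{-c}$ if $d_x=d$, and $\chi_N\le\exp\{-c(\log n)^{d_x/d}\}$ if $d_x<d$, for large $n$.

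No completeness condition is needed, and the exponent $1/4$ depends on neither smoothness nor dimension. The reason is that some instrument is nearly orthogonal to the range of $T$ but still measures $\|h-h_0\|_2^2$. This is an infinite-dimensional form of second-order identification (Sargan, 1983).

**Remark 5.1.** Take $U$ standard normal and $V$ wrapped normal in Condition 5.1. This design is analytic, and the optimal radius for $\int wh$ is of order $(\log n)^{-s}$. For almost every $b$ and all small $t\ne0$, the optimal radius under $f_{t,b}$ is polynomially small. The two designs have the same $T$, so no function of $T$ can determine the optimal rate. The example also shows that the exceptional set in Theorem 5.2 contains designs of economic interest.

## 6. Conclusion

Under Assumptions 3.1 and 3.2, the local information in a conditional moment model is that of the nonlinear Gaussian problem (2.2). One procedure attains this benchmark and remains valid throughout the model. For NPQIV, the benchmark gives a sharp root-$n$ threshold in triangular designs and shows that logarithmic rates are exceptional among analytic designs.

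The results have three limits. Residuals are bounded. Optimality, unlike coverage, is proved only near point identified distributions. The theory is asymptotic, and we make no claim that the minimax rule for (2.1) is fast to compute. Coverage is preserved by any other rule with the correct level in (2.1).

## References

Ai, C., and X. Chen (2012). The semiparametric efficiency bound for models of sequential moment restrictions containing unknown functions. *J. Econometrics* 170.

Andrews, D. W. K. (2017). Examples of $L^2$-complete and boundedly-complete distributions. *J. Econometrics* 199.

Andrews, I. (2018). Valid two-step identification-robust confidence sets for GMM. *Rev. Econ. Stat.* 100.

Andrews, I., and A. Mikusheva (2022). Optimal decision rules for weak GMM. *Econometrica* 90.

Bennett, A., N. Kallus, X. Mao, W. Newey, V. Syrgkanis and M. Uehara (2023). Source condition double robust inference on functionals of inverse problems. arXiv:2307.13793.

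Bickel, P., and Y. Ritov (1988). Estimating integrated squared density derivatives. *Sankhyā A* 50.

Bousquet, O. (2002). A Bennett concentration inequality and its application to suprema of empirical processes. *C. R. Math.* 334.

Breunig, C., and X. Chen (2021). Simple adaptive estimation of quadratic functionals in nonparametric IV models. arXiv:2101.12282.

Brown, L., and M. Low (1996). Asymptotic equivalence of nonparametric regression and white noise. *Ann. Statist.* 24.

Chamberlain, G. (1987). Asymptotic efficiency in estimation with conditional moment restrictions. *J. Econometrics* 34.

Chen, X., V. Chernozhukov, S. Lee and W. Newey (2014). Local identification of nonparametric and semiparametric models. *Econometrica* 82.

Chen, X., and T. Christensen (2018). Optimal sup-norm rates and uniform inference on nonlinear functionals of nonparametric IV regression. *Quant. Econ.* 9.

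Chen, X., and D. Pouzo (2012). Estimation of nonparametric conditional moment models with possibly nonsmooth generalized residuals. *Econometrica* 80.

Chen, X., and D. Pouzo (2015). Sieve Wald and QLR inferences on semi/nonparametric conditional moment models. *Econometrica* 83.

Chen, X., D. Pouzo and J. Powell (2019). Penalized sieve GEL for weighted average derivatives of nonparametric quantile IV regressions. arXiv:1902.10100.

Chen, X., and M. Reiss (2011). On rate optimality for ill-posed inverse problems in econometrics. *Econometric Theory* 27.

Chernozhukov, V., and C. Hansen (2005). An IV model of quantile treatment effects. *Econometrica* 73.

Chernozhukov, V., W. Newey and A. Santos (2023). Constrained conditional moment restriction models. *Econometrica* 91.

Dunker, F., J.-P. Florens, T. Hohage, J. Johannes and E. Mammen (2014). Iterative estimation of solutions to noisy nonlinear operator equations in nonparametric instrumental regression. *J. Econometrics* 178.

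Graham, E., and A. Rotnitzky (2026). On local inference for functionals of ill-posed inverse problems. arXiv:2610.19350.

Horowitz, J., and S. Lee (2007). Nonparametric instrumental variables estimation of a quantile regression model. *Econometrica* 75.

Hunt, B., T. Sauer and J. Yorke (1992). Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces. *Bull. Amer. Math. Soc.* 27.

Ingster, Y., and I. Suslina (2003). *Nonparametric Goodness-of-Fit Testing under Gaussian Models.* Springer.

Meister, A. (2011). Asymptotic equivalence of functional linear regression and a white noise inverse problem. *Ann. Statist.* 39.

Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. *Ann. Statist.* 24.

Sargan, J. D. (1983). Identification and lack of identification. *Econometrica* 51.

Smucler, E., J. Robins and A. Rotnitzky (2025). On the asymptotic validity of confidence sets for linear functionals of solutions to integral equations. arXiv:2502.16673.

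van der Vaart, A., and J. Wellner (1996). *Weak Convergence and Empirical Processes.* Springer.

## Appendix: Proofs

### A.1 Auxiliary lemmas

If $A_1,A_2\succeq\sigma^2I$, Pinsker's inequality and the formula for the Gaussian Kullback–Leibler divergence give, with a universal $C$,
$$\mathrm{TV}(N(a_1,A_1),N(a_2,A_2))\le|a_1-a_2|/\sigma+C\|A_1-A_2\|_F/\sigma^2.\tag{A.1}$$

**Lemma A.1.** Let $g_i$ be i.i.d. vectors with $|g_i|\le\zeta$, mean $\mu$ and covariance $\Omega$. Let $\varsigma$ be an independent standard normal vector. Then, with a universal $C$,
$$\mathrm{TV}\Big(\mathrm{Law}\big(N^{-1/2}\textstyle\sum_{i\le N}g_i+\sigma\varsigma\big),\ N(\sqrt N\mu,\Omega+\sigma^2I)\Big)\le C\zeta^3/(\sigma^3\sqrt N).$$

**Proof.** For a Borel set $A$, put $H(x)=\Pr(x+\sigma\varsigma\in A)$. Differentiating the normal density shows that the third derivative of $H$ in direction $v$ is at most $C|v|^3/\sigma^3$ in absolute value. Replace the $g_i$ one at a time by $N(\mu,\Omega)$ vectors, as in Lindeberg's method. The first two Taylor terms agree. Both centered vectors have third absolute moment at most $8\zeta^3$, so each replacement costs at most $C\zeta^3\sigma^{-3}N^{-3/2}$. *Q.E.D.*

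For a unit vector $u$ we have $u'g_J=\rho'\Pi p^J$ with $\|\Pi\|_F=1$. Assumption 3.1 therefore gives
$$\|u'g_J(\cdot,\alpha)\|_{L^2(P_0)}\le C,\qquad\|u'\{g_J(\cdot,\alpha)-g_J(\cdot,\bar\alpha)\}\|_{L^2(P_0)}\le C\,\mathsf d(\alpha,\bar\alpha).\tag{A.2}$$

**Lemma A.2.** Let Assumption 3.1 hold, let $dP/dP_0\le2$, and let $\mathbb G_N$ be the empirical process of $N$ draws from $P$. For $\delta$ in a bounded subset of $(0,\infty)$,
$$E_P\sup_{\mathsf d(\alpha,\bar\alpha)\le\delta}\big|\mathbb G_N\{g_J(\cdot,\alpha)-g_J(\cdot,\bar\alpha)\}\big|\le C\big\{\delta^{1-\nu}+\delta\sqrt J+\sqrt{J/N}\,(J+\delta^{-2\nu})\big\}.$$

**Proof.** We use two results for a class $\mathcal F$ whose members are bounded by $b$ and have $L^2(P)$ norm below $\delta$. Let $\mathcal I=\int_0^\delta\{1+\log N_{[\,]}(t,\mathcal F,L^2(P))\}^{1/2}dt$. Lemma 3.4.2 of van der Vaart and Wellner (1996) states that
$$E\|\mathbb G_N\|_{\mathcal F}\le C\mathcal I\{1+b\mathcal I/(\delta^2\sqrt N)\}.$$
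Talagrand's inequality (Bousquet, 2002) gives, with probability at least $1-e^{-x}$,
$$\|\mathbb G_N\|_{\mathcal F}\le C\{E\|\mathbb G_N\|_{\mathcal F}+\delta\sqrt x+bx/\sqrt N\}.$$

Fix a unit vector $u$ and let $\mathcal F=\{u'[g_J(\cdot,\alpha)-g_J(\cdot,\bar\alpha)]:\mathsf d(\alpha,\bar\alpha)\le\delta\}$. Its members are bounded by $2\xi\sqrt J$ and have norm at most $C\delta$. A $\mathsf d$-ball of radius $t$ around $\alpha_k$ yields a bracket of half-width $|\Pi p^J|\sup_{\mathsf d(\alpha,\alpha_k)\le t}|\rho(\cdot,\alpha)-\rho(\cdot,\alpha_k)|$, whose norm is at most $Ct$. Hence $\mathcal I\le C\delta^{1-\nu}$.

Take a union bound over a $1/2$-net of the unit sphere, which has at most $5^{d_\rho J}$ points, and integrate the tail. *Q.E.D.*

### A.2 Proofs for Section 4

We repeatedly use that $\epsilon_n^{-C}M_n^{-c}\to0$ for all $c,C>0$.

**Proof of Lemma 4.1.** Expectations in this proof are under $P$. The variable $\sqrt{n_1}|\bar g_{1,J}(\alpha)|$ has mean at most $\xi\sqrt J$. By the bounded differences inequality, it exceeds $\xi\sqrt J(1+2\sqrt{M_n})$ with probability at most $e^{-2M_n}$. Since $|\mathcal J_n|\le\log n$, we get $P(\alpha\notin\widehat{\mathcal A})\le1/\log n$.

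Now condition on $I_1$, with $\alpha\in\widehat{\mathcal A}$. Put
$$\zeta^2=\xi^2\hat J,\qquad t=M_n^{-1/2},\qquad v=E|g(Z,\tilde\alpha)-g(Z,\alpha)|^2 .$$

Suppose $v>2t$. Then $\widehat D\le t$ forces the sample mean of $|g(Z_i,\tilde\alpha)-g(Z_i,\alpha)|^2$ below $v/2$. Each summand has variance at most $4\zeta^2v$. By Chebyshev's inequality this event has probability at most $8\zeta^2/(n_2t)$.

Suppose $v\le2t$. Because $Eg(Z,\alpha)=0$,
$$E|\hat\mu(\alpha)-\sqrt{n_3}Eg(Z,\tilde\alpha)|\le(2t/\epsilon_n)^{1/2}.$$
In either case,
$$E\|\widehat\Omega-\epsilon_nI-\operatorname{Var}g(Z,\tilde\alpha)\|_F\le C\zeta^2/\sqrt{n_2}.\tag{A.3}$$
By Lemma A.1 and (A.1), when $v\le2t$ the expected total variation distance is at most
$$C\big\{\zeta^3\epsilon_n^{-3/2}n^{-1/2}+\sqrt t/\epsilon_n+\zeta^2\epsilon_n^{-3/2}n^{-1/2}\big\}.$$
The bounds in both cases vanish uniformly, since $\zeta^2\le\xi^2n^{1/3}/\log n$. *Q.E.D.*

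For the next two proofs, write $\rho_0=\rho(Z,\alpha_0)$ and
$$\mu_J(\alpha)=Eg_J(Z,\alpha),\quad\Omega_J=\operatorname{Var}g_J(Z,\alpha_0),\quad\psi_J=\Omega_J^{-1/2}g_J(Z,\alpha_0),\quad\theta_J(\alpha)=\Omega_J^{-1/2}\mu_J(\alpha).$$
The eigenvalues of $\Omega_J$ lie in $[c,C]$.

The map $v\mapsto\rho_0'\Sigma^{-1/2}v(X)$ is an isometry from $L^2(P_{0,X})^{d_\rho}$ into $L^2(P_0)$. It sends $\mathcal V_J=\{\Sigma^{1/2}\Pi p^J\}$ onto the span of the orthonormal components of $\psi_J$. Also $E[\psi_J\rho_0'\Sigma^{-1}m(X,\alpha)]=\theta_J(\alpha)$. Thus $\theta_J(\alpha)$ lists orthonormal coordinates of the projection of $\Sigma^{-1/2}m(\cdot,\alpha)$ on $\mathcal V_J$. By Assumption 3.2(i) and nesting, the residual of this projection has norm
$$\|\rho_0'\Sigma^{-1}m(X,\alpha)-\theta_J(\alpha)'\psi_J\|_{L^2(P_0)}=o(n^{-1/2}),\tag{A.4}$$
uniformly in $\alpha$ and $J\ge J_n$. In particular $Q(\alpha)^{1/2}=|\theta_J(\alpha)|+o(n^{-1/2})$.

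**Proof of Lemma 4.2.** Take any sequence of pairs in $\mathcal N(r_n)$, with $dP/dP_0=1+\ell$.

*Step 1: localization.* Apply Lemma A.2 with $\bar\alpha=\alpha_0$ and a fixed $\delta$ exceeding the diameter of $\mathcal A$. This gives $\sup_\alpha|\mathbb G_{n_1}g_{J_n}(\cdot,\alpha)|=O_P(\sqrt{J_n})$. Since $J_n\in\mathcal J_n$,
$$\sup_{\alpha\in\widehat{\mathcal A}}\big|\mu_{J_n}(\alpha)+E[\ell g_{J_n}(Z,\alpha)]\big|=O_P\big(\sqrt{J_nM_n/n_1}\big)=o_P(r_n).$$
By (A.2), $|E[\ell g_{J_n}(Z,\alpha)]|\le Cr_n$. So (A.4) gives $\widehat{\mathcal A}\subset\mathcal A(C_1r_n)$ wpa1, for a fixed $C_1$.

Put $\omega_n=\omega(C_1r_n)$. Bessel's inequality gives $|E[\ell\psi_{J_n}]|\le r_n$. Using (A.2) again,
$$\sup_{\alpha\in\widehat{\mathcal A}}|\theta_{J_n}(\alpha)|\le r_n+Cr_n\omega_n+o_P(r_n).$$
Hence $\widehat{\mathcal A}\subset\mathcal A((1+\eta)r_n)$ wpa1.

We also have $\hat\delta\le2\omega_n$ wpa1. Assumption 3.2(ii) then gives $\hat J\ge J_n$ and $M_n\hat J\hat\delta^2\le1$. Condition on $I_1$ and these events. Assumption 3.1(ii) gives $E_P\widehat D\le C\hat J\hat\delta^2\le C/M_n$, so the diagnostic is passed wpa1.

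*Step 2: the fitted mean.* Put $\Delta g=g(\cdot,\tilde\alpha)-g(\cdot,\alpha)$. Then
$$\hat\mu(\alpha)=\sqrt{n_3}\{\mu(\tilde\alpha)-\mu(\alpha)\}+\sqrt{n_3}E[\ell\,\Delta g]+\sqrt{n_3/n_2}\,\mathbb G_{n_2}\Delta g .$$
The second term is at most $C\sqrt nr_n\omega_n\to0$. Lemma A.2, with $\delta=(M_n\hat J)^{-1/2}$, bounds the expected supremum of the third by
$$C\epsilon_n^{-1/2}M_n^{-(1-\nu)/2}+CM_n\epsilon_n^{-1}(\log n)^{-3/2}\to0 .$$

*Step 3: the fitted covariance.* For unit vectors $u$, (A.2) gives
$$|E[\ell\{u'g(Z,\tilde\alpha)\}^2]|\le Cr_n\hat J^{1/2},\qquad|E\{u'g(Z,\tilde\alpha)\}^2-u'\Omega u|\le C\omega_n,\qquad|E_Pu'g(Z,\tilde\alpha)|\le Cr_n .$$
All three bounds vanish. With (A.3), $\widehat\Omega-\Omega=o_P(1)$ in operator norm.

*Step 4: the kernel.* By Steps 2 and 3 and (A.1), we may replace $\hat\mu(\alpha)$ by $\sqrt{n_3}\{\mu(\tilde\alpha)-\mu(\alpha)\}$ at a uniform cost of $o_P(1)$. The map $x\mapsto\Omega^{-1/2}\{\mu(\tilde\alpha)-x/\sqrt{n_3}\}$ then produces
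$$N\big(\theta(\alpha),\ \Omega^{-1/2}\widehat\Omega\Omega^{-1/2}/n_3\big).$$
Wpa1 this covariance is at most $I/\{(1-\eta)n\}$. Add independent normal noise to make it equal, and append white noise of the same level on $\mathcal V_{\hat J}^\perp$. By (A.4), the result is within $o(1)$ of $G_{(1-\eta)n,\alpha}$. *Q.E.D.*

**Proof of Lemma 4.3.** Write $\psi=\psi_{J_n}$, $\theta=\theta_{J_n}(\alpha)$ and $\omega_n=\omega(r_n)$. All bounds are uniform over $\alpha\in\mathcal A((1-\eta)r_n)$. Note that $nr_n^3\to0$ and $J_n\le nr_n^2$.

*Step 1: laws in the model.* Put
$$\Gamma_\alpha=E[\rho(Z,\alpha)\rho_0'\mid X],\qquad\ell_\alpha=-\rho_0'\Gamma_\alpha^{-1}m(X,\alpha),\qquad dP_\alpha=(1+\ell_\alpha)\,dP_0 .$$
By Assumption 3.1(ii), $\|\Gamma_\alpha-\Sigma\|_F+|m(X,\alpha)|\le C\omega_n$ a.s. So $\Gamma_\alpha$ is invertible and $|\ell_\alpha|\le C\omega_n\to0$.

We have $E[\ell_\alpha\mid X]=0$ and $E[\rho(Z,\alpha)(1+\ell_\alpha)\mid X]=0$, so $(P_\alpha,\alpha)\in\mathcal M$. Replacing $\Gamma_\alpha$ by $\Sigma$ changes $\ell_\alpha$ by at most $C\omega_nr_n=o(n^{-1/2})$ in $L^2(P_0)$. Hence $(P_\alpha,\alpha)\in\mathcal N(r_n)$ for large $n$, and (A.4) gives
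$$\|\ell_\alpha+\theta'\psi\|_{L^2(P_0)}=o(n^{-1/2}).$$

*Step 2: an exponential family.* Let $dR_\theta\propto\exp(-\theta'\psi)\,dP_0$. We have $|\theta'\psi|\le Cr_n\sqrt{J_n}\to0$ and $\|\theta'\psi\|_{L^2(P_0)}\le r_n$. Therefore
$$\|dR_\theta/dP_0-1+\theta'\psi\|_{L^2(P_0)}\le Cr_n^2\sqrt{J_n}=o(n^{-1/2}).\tag{A.5}$$
The densities of $R_\theta$ and $P_\alpha$ exceed $1/2$, so their Hellinger distance is $o(n^{-1/2})$. Thus $\mathrm{TV}(R_\theta^n,P_\alpha^n)\to0$. By (A.5), Bessel's inequality and $|\psi|^2\le CJ_n$,
$$|E_{R_\theta}\psi+\theta|=o(n^{-1/2}),\qquad\|\operatorname{Var}_{R_\theta}\psi-I\|_F\le Cr_nJ_n\to0 .$$

*Step 3: smoothing the sufficient statistic.* Add to a sample from $R_\theta$ an independent observation $H\sim N(\sqrt{\eta n}\,\theta,I)$. In the enlarged experiment,
$$S^*=-n^{-1/2}\textstyle\sum_i\psi(Z_i)+\sqrt\eta\,H$$
is sufficient for $\theta$, by the factorization theorem. So a kernel free of $\theta$ maps the law of $S^*$ to $R_\theta^n$.

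By Lemma A.1 and (A.1), the law of $S^*$ is within $o(1)$ of $N((1+\eta)\sqrt n\,\theta,(1+\eta)I)$. Under $G_{(1+\eta)n,\alpha}$, this is exactly the law of $(1+\eta)\sqrt n$ times the coordinates of $\mathbb Y$ in $\mathcal V_{J_n}$. Composing the two maps gives $\mathsf K_n$. *Q.E.D.*

**Proof of Theorem 4.1.** Compose any procedure with $\mathsf K_n$. The resulting benchmark rule has risk at $\alpha$ within $o(1)$ of the procedure's risk at $(P_\alpha,\alpha)$. This proves the first inequality. The second is trivial.

For the third, compose a nearly minimax benchmark rule with $\widehat{\mathsf K}$. By Lemma 4.2, the minimax risk of (2.1) is at most $\mathcal R_{(1-\eta)n}((1+\eta)r_n)+o_P(1)$. Wpa1 the true $\alpha$ lies in $\widehat{\mathcal A}$ and the diagnostic is passed. By Lemma 4.1, the conditional risk of $\hat a_n$ then exceeds its risk at $\alpha$ in (2.1) by $o_P(1)$. Losses are bounded, so we may take expectations. *Q.E.D.*

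**Proof of Theorem 4.2.** For Result (1), suppose $\alpha\in\widehat{\mathcal A}$. If the diagnostic fails, $\widehat C$ covers. If it is passed, the conditional probability of noncoverage is at most $\tau$ plus the total variation distance in Lemma 4.1. That lemma gives the claim.

For Result (2), take a benchmark estimator with error probability at most $\tau-\eta$ at some radius, and compose it with $\widehat{\mathsf K}$. On the event that the inclusion in Lemma 4.2 holds and the distance there is at most $\eta$, its error probability in (2.1) at that radius is at most $\tau$.

For Result (3), the estimator in the statement errs by more than $c_n$ with probability at most $\tau+o(1)$, uniformly on $\mathcal N(r_n)$. Compose it with $\mathsf K_n$. *Q.E.D.*

### A.3 Proofs for Section 5

We use standard properties of Hölder balls. Their sup-norm entropy at scale $t$ is $O(t^{-d/s})$, so Assumption 3.1(iii) holds with $\nu=d/s$. If $z^K$ is the Fourier partial sum of $z$ over $|k|\le K$, then on a $C^s$ ball
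$$\|z-z^K\|_2\le CK^{-s},\qquad\|z\|_\infty\le C\big(K^{-s}+K^{d/2}\|z^K\|_2\big).\tag{A.6}$$
Optimizing over $K$ gives $\|z\|_\infty\le C\|z\|_2^{2s/(2s+d)}$.

Assumption 3.1(i) is immediate. Write $\Delta=h-h_0$. Assumption 3.1(ii) follows once
$$\Pr(|U-\Delta(Y_2)|\le t\mid X)\le Ct\quad\text{for all }t>0,\ h\in\mathcal A.\tag{A.7}$$

For lower bounds we use the following *testing bound*. Suppose a mixture of laws $G_{N,h}$, over $h\in\mathcal A(r)$ with $\|\phi(h)-\phi(h_0)\|>2x$, is at distance less than $1-2\tau$ from $G_{N,h_0}$. Then $\chi_N\ge x$. Otherwise the event $\|\hat\phi-\phi(h_0)\|\le x$ would separate the two laws by at least $1-2\tau$.

**Proof of Theorem 5.1.**

*Step 1: an exact change of variables.* By Condition 5.1(iii), $u\mapsto u-\Delta(v+\lambda u)$ has slope at least $1/2$. Conditioning on $(X,V)$ gives (A.7). The unique zero of this map is $\tilde\Delta(v)$, where $\tilde\Delta=\Delta\circ(\mathrm{id}-\lambda\Delta)^{-1}$. Put $z=F(\tilde\Delta)-\gamma$. Since $\{Y_1\le h(Y_2)\}=\{U\le\tilde\Delta(X+V)\}$,
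$$m(x,h)=E\,z(x+V).$$
So the benchmark is a linear deconvolution problem in $z$.

By the inverse function theorem and the chain rule, $z$ stays in a $C^s$ ball, and $\|z\|_\infty\asymp\|\Delta\|_\infty$. Conversely, every $z$ of sufficiently small $C^s$ norm arises from some $h\in\mathcal A$: take $\tilde\Delta=F^{-1}(\gamma+z)$ and $\Delta=\tilde\Delta\circ(\mathrm{id}+\lambda\tilde\Delta)^{-1}$.

The shear $(v,u)\mapsto(v+\lambda u,u)$ preserves Lebesgue measure. It maps the region between $0$ and $\tilde\Delta$ onto the region between $0$ and $\Delta$. Hence
$$\phi(h)-\phi(h_0)=\int\!\!\int_0^{\tilde\Delta(v)}w(v+\lambda u)\,du\,dv=\frac1{f(0)}\int wz+\int\kappa z^2+O\Big(\int|z|^3\Big),\tag{A.8}$$
where
$$\kappa=\frac{\lambda'\nabla w-wf'(0)/f(0)}{2f(0)^2}.$$
The two terms of the numerator are orthogonal in $L^2$ and the first is nonzero. So $\kappa$ is a nonzero trigonometric polynomial.

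*Step 2: Assumption 3.2.* Take $nr_n^2=J_nM_n^2$.

In the mild case, put $t=s+a$ and $J_n\asymp(\sqrt nM_n)^{d/t}$. Then $nr_n^2=n^{d/(2t)+o(1)}\le n^{1/4}$ for large $n$. The approximation error in (i) is $O(J_n^{-t/d})=o(n^{-1/2})$. On $\mathcal A(r)$ we have $\|z^K\|_2\le CK^ar$, so (A.6) gives
$$\|z\|_2\le Cr^{s/t},\qquad\omega(r)^2\le Cr^{2s/(2t+d)}.$$
Part (ii) follows because $s(2t-d)/(2t+d)\ge6d/5>d$.

In the severe case, let $J_n$ be of order $(\log n)^{d/a}$ with a large constant, which gives (i). Using (A.6) with $c_1K^a=(\log n)/4$ gives $\|z\|_\infty\le C(\log n)^{-s/a}$ on $\mathcal A(Cr_n)$. Part (ii) follows because $s>d$.

*Step 3: upper bounds.* Inverting the Fourier coefficients of $\mathbb Y$ for $|k|\le K$ gives $\hat z^K=z^K+e^K$. Here $e^K$ is centered Gaussian, and its covariance operator is diagonal in the Fourier basis with eigenvalues $\gamma(1-\gamma)/(N|\varphi_k|^2)$. If $K$ exceeds the degree of $w$, then $f(0)^{-1}\int w\hat z^K$ estimates the linear term of (A.8) with error $N(0,\sigma^2/N)$.

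In the severe case the remaining terms of (A.8) are $O(\varrho_n)$ by Step 2.

In the mild case take $K\asymp n^{2/(4t+d)}$, so that $K^{-2s}\asymp\varrho_n$. Estimate $\int\kappa z^2$ by $\int\kappa(\hat z^K)^2-E\int\kappa(e^K)^2$. Uniformly on $\mathcal A(r)$, the remaining errors are as follows.

- The bias $\int\kappa\{(z^K)^2-z^2\}$ involves only frequencies of $z$ above $K-\deg\kappa$. It is therefore $O(K^{-2s})$.
- The centered quadratic form in $e^K$ has variance $O(K^{4a+d}/N^2)=O(K^{-4s})$.
- The cross term $2\int\kappa z^Ke^K$ has variance at most $CN^{-1}\sum_{|k|\le K}(1+|k|)^{2a}|z_k|^2$. Apply (A.6) on dyadic blocks. If $a<s$, the sum is $o(1)$, because $\|z\|_2\to0$. If $a\ge s$, the sum is $O(K^{2a-2s}\log K)$ and the variance is $o(K^{-4s})$.
- The cubic term in (A.8) is at most $C\omega(r)^2r^{2s/t}\le C\omega(r)^2nr_n^2\,n^{-s/t}=o(\varrho_n)$.

The total error is $N(0,\sigma^2/N)+O_P(\varrho_n)+o_P(n^{-1/2})$. This gives the upper bounds in Results (1) and (2).

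*Step 4: the parametric lower bound.* Let $z_k=\vartheta N^{-1/2}w_k/|\varphi_k|^2$ with $|\vartheta|\le\bar\vartheta$. By (A.8), this is a normal location model in which $\phi(h)-\phi(h_0)$ equals, up to $O(1/N)$, a mean observed with variance $\sigma^2/N$. The uniform prior on $[-\bar\vartheta,\bar\vartheta]$, with $\bar\vartheta\to\infty$, gives $\liminf\sqrt N\chi_N\ge\Phi^{-1}(1-\tau/2)\sigma$.

*Step 5: the lower bound $\varrho_n$.* In the severe case, take a trigonometric polynomial $\beta$ with $\int\kappa\beta^2\ne0$, and put $z=cK^{-s}\beta(v)\cos(2\pi Kv_1)$. Let the integer $K$ be of order $(\log n)^{1/a}$ with a large constant. Then $Q(h)\le n^{-2}$ and $\int wz=0$. By (A.8), $|\phi(h)-\phi(h_0)|\asymp\varrho_n$, and the testing bound applies.

In the mild case we use a random sign mixture, as in Ingster and Suslina (2003). Keep $K$ from Step 3. Let $\beta$ be the $p$-th power of the Laplacian applied to a nonzero smooth bump $\beta^0$, with $2p\ge\max(a,s+1)$. In a cube where $\kappa$ is bounded away from zero, place $\asymp K^d$ functions $\beta_j=\beta(K(\cdot-v_j))$ whose underlying bumps have disjoint supports. For signs $\iota_j$, put
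$$z^\iota=cK^{-s}\textstyle\sum_j\iota_j\beta_j .$$
For small $c$ this comes from some $h^\iota\in\mathcal A$. Integration by parts gives $\int wz^\iota=O(K^{-s-2p})$. By (A.8), $|\phi(h^\iota)-\phi(h_0)|\asymp\varrho_n$ uniformly in $\iota$.

For any coefficient vector $x$,
$$\Big\|E\sum_jx_j\beta_j(\cdot+V)\Big\|_2^2\le CK^{-2a-d}|x|^2.\tag{A.9}$$
For frequencies $|k|>K$ this follows from $|\varphi_k|\le CK^{-a}$. For $|k|\le K$, the Laplacian contributes a factor $(2\pi|k|/K)^{2p}$, and $|\varphi_k|(|k|/K)^{2p}\le CK^{-a}$. In particular $nQ(h^\iota)\le CK^{d/2}=o(J_n)$, so $h^\iota\in\mathcal A(r)$.

Let $A$ be $Nc^2K^{-2s}/\{\gamma(1-\gamma)\}$ times the Gram matrix of the functions $E\beta_j(\cdot+V)$. By (A.9), $\|A\|_F^2\le Cc^4N^2K^{-4t-d}\le Cc^4$. Under $G_{N,h_0}$, the likelihood ratio of the uniform mixture has second moment $E\exp(\iota'A\tilde\iota)$, where $\iota,\tilde\iota$ are independent sign vectors. Using $\cosh x\le e^{x^2/2}$ twice replaces both by standard normal vectors. So, for small $c$,
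$$E\exp(\iota'A\tilde\iota)\le\det(I-A^2)^{-1/2}\le\exp(\|A\|_F^2).$$
The total variation distance is therefore at most $Cc^2$, and the testing bound completes Result (1).

For Result (3), Lemma 4.3 transfers the total variation bounds of this step to the laws $P_h^n$. Under $P_0$, the interval then contains both $\phi(h_0)$ and a point at distance at least a constant times $\varrho_n$ from it, with probability at least $1-2\tau-Cc^2-o(1)$. *Q.E.D.*

**Proof of Theorem 5.2.** Inner products in this proof are those of $\mathcal B$. Under $f_{t,b}$,
$$m(\cdot,h)=\int\!\!\int_0^{\Delta(y)}f(u,y\mid\cdot)\,du\,dy+t\,b\int\Lambda(\Delta(y))\,dy.\tag{A.10}$$
Because $|\Delta|\le2B$, we have $\int\Lambda(\Delta)\ge c\varepsilon^2$, where $\varepsilon=\|\Delta\|_2$.

*Step 1: a random $b$ avoids low-dimensional subspaces.* Let $\mathcal E_K\subset\mathcal B$, $K=1,2,\dots$, be nonrandom subspaces. Let $j_K\ge K$ be integers exceeding $\dim\mathcal E_K$. Choose a unit vector $q_K\perp\mathcal E_K$ in the span of $e_1,\dots,e_{j_K}$.

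One coordinate of $q_K$ is at least $j_K^{-1/2}$ in absolute value. Given the other $\upsilon_j$, the variable $\langle q_K,b\rangle$ is therefore uniform on an interval of half-length at least $j_K^{-3/2}$. So $\Pr(|\langle q_K,b\rangle|\le j_K^{-4})\le K^{-5/2}$. By the Borel–Cantelli lemma, almost surely
$$|\langle q_K,b\rangle|\ge j_K^{-4}\quad\text{for all large }K.\tag{A.11}$$
We apply this to two sequences of subspaces, both determined by $f$ and $B$.

*Step 2: identification.* Multiply $f$ by a smooth cutoff in $u$ that equals one on $[-2B,2B]$, and expand it in a Fourier series in $(u,y)$. Let $\mathcal E_K$ be spanned by the real and imaginary parts of the coefficients of order at most $K$, and take $j_K\le CK^{d+1}$. By smoothness,
$$\sup_{|u|\le2B,\ y}|\langle q_K,f(u,y\mid\cdot)\rangle|=O(K^{-p})\quad\text{for every }p.$$
If $m(\cdot,h)=0$, then (A.10) and (A.11) give $\varepsilon^2=O(K^{4(d+1)-p})$. Hence $h=h_0$. The set $\mathcal A$ is compact in sup norm and $Q$ is continuous on it. So $Q$ is bounded away from zero outside any neighborhood of $h_0$.

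*Step 3: stability.* Now let $\mathcal E_K$ be spanned by the real and imaginary parts of the Fourier coefficients in $y$, of order at most $K$, of $f(0,y\mid\cdot)$ and $\partial_uf(0,y\mid\cdot)$. Take $j_K\le CK^d$. Analyticity in $y$ and Taylor's formula in $u$ give, for some $c_2>0$,
$$|\langle q_K,f(u,y\mid\cdot)\rangle|\le C(e^{-c_2K}+u^2),\qquad|u|\le2B .$$
By (A.10) and (A.11), for large $K$,
$$|\langle q_K,m(\cdot,h)\rangle|\ge c\,j_K^{-4}\varepsilon^2-Ce^{-c_2K}-C\varepsilon^2\|\Delta\|_\infty .$$

Take $K=\lceil(3/c_2)\log(1/\varepsilon)\rceil$. Since $\|\Delta\|_\infty\le C\varepsilon^{2s/(2s+d)}$, the first term is at least twice the sum of the other two for small $\varepsilon$. On the other hand, $q_K$ has only $j_K$ coordinates, so
$$|\langle q_K,m(\cdot,h)\rangle|\le\exp(c_0j_K^{1/d_x})\,\|m(\cdot,h)\|_2 .$$
These two inequalities prove (5.1).

*Step 4: the assumptions and upper bounds.* The space $\mathcal B$ embeds continuously in $L^\infty$. So $f_{t,b}$ and $\partial_uf_{t,b}$ are bounded for $u$ near $[-2B,2B]$. This gives (A.7), and also
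$$\|m(\cdot,h)-T\Delta\|_\infty\le C\varepsilon^2.\tag{A.12}$$

By (A.10), $m(\cdot,h)$ is bounded in $\mathcal B$. Assumption 3.2(i) therefore holds with $J_n$ of order $(\log n)^{d_x}$ with a large constant. Take $nr_n^2=J_nM_n^2$. By Step 2 and (5.1), uniformly on $\mathcal A(Cr_n)$,
$$\varepsilon\le n^{-1/4+o(1)}\ \text{ if }d_x>d,\qquad\varepsilon\le\exp\{-c(\log n)^{d_x/d}\}\ \text{ if }d_x\le d .$$
Together with $\|\Delta\|_\infty\le C\varepsilon^{2s/(2s+d)}$, this verifies Assumption 3.2(ii).

Clearly $\chi_N\le\sup_{h\in\mathcal A(r)}\|\phi(h)-\phi(h_0)\|$. This gives every upper bound in Results (2) and (3). For the linear functionals in Result (2), use $\|T\Delta\|_2\le C(r+\varepsilon^2)$, which follows from (A.12).

*Step 5: lower bounds.* Fix $\bar y$. Let $\beta$ be the $p$-th power of the Laplacian applied to a smooth bump, with $2p\ge s$ and $\beta(0)\ne0$. Put
$$\Delta=cK^{-s}\beta(K(\cdot-\bar y)),\qquad K^{2s+d}=\sqrt n .$$
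For small $c$, $h=h_0+\Delta\in\mathcal A$. Integration by parts gives $\|T\Delta\|_\infty\le CcK^{-s-d-2p}$. With (A.12), $Q(h)^{1/2}\le Cc\,n^{-1/2}$. So $h\in\mathcal A(r)$, and the testing bound applies for small $c$. Since $\|\Delta\|_2\asymp n^{-1/4}$ and $|\Delta(\bar y)|\asymp n^{-s/(4s+2d)}$, the lower bounds in Result (2) follow. *Q.E.D.*
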